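\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\VSP}{\operatorname{VSP}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
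\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Varieties of sums of powers of ternary forms]{The Kodaira dimension of the varieties of sums of powers of ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Kodaira dimension of the variety of decompositions of a general ternary form of degree $d\geq 5$ into $n$ powers of linear forms. Let $g=\binom{d-1}{2}$. The variety is of general type for $n<g$, has a model with canonical singularities and trivial canonical bundle for $n=g$, and is uniruled for $n>g$.
\end{abstract}

\maketitle

\section*{Introduction}

The ways of writing a form $f$ of degree $d$ as a sum
$$f=\ell_1^d+\dots+\ell_n^d$$
of powers of linear forms have been studied since Sylvester. They are parametrized by the \emph{variety of sums of powers} $\VSP(f,n)$. When $f$ is general and this variety is finite, one asks for its cardinality: it is $1$ for ternary quintics, $5$ for ternary septics and $16$ for ternary octics (see \cite{RS}, and \cite{HOOS} for numerical computations in higher degree). When its dimension is positive, one asks what kind of variety it is. Mukai discovered that six summands for a ternary quartic give a Fano threefold of genus $12$, and that ten summands for a ternary sextic give a K3 surface of genus $20$ (\cite{Muk1}, \cite{Muk2}). Ranestad and Schreyer studied these and other cases by means of syzygies in \cite{RS}. Iliev and Ranestad showed in \cite{IR} that ten summands for a cubic in six variables give a hyperk\"ahler fourfold.

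All these descriptions concern small degrees. The problem of finding the birational type of $\VSP(f,n)$ in arbitrary degree was taken up by Massarenti and Mella in \cite{MM}, whose results concern rationality, unirationality and rational connectedness. To our knowledge, the Kodaira dimension was not known even for the threefold of decompositions of a general ternary septic into $13$ powers.

In this paper we compute the Kodaira dimension for ternary forms, for every degree $d\geq5$ and every number of summands. It depends only on how $n$ compares with the genus of the plane curve $f=0$. We work over $\CC$.

\begin{maintheorem}\label{theo:A}
Let $f$ be a general ternary form of degree $d\geq 5$. Set $N=\binom{d+2}{2}$ and $g=\binom{d-1}{2}$, and suppose $N/3<n\leq N$. Then $\VSP(f,n)$ is irreducible of dimension $3n-N$, and the following statements hold.
\begin{enumerate}[\rm(i)]
\item If $n<g$, it is of general type.
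\item If $n=g$, it is birational to a normal projective variety with canonical singularities and trivial canonical bundle. In particular, its Kodaira dimension is $0$.
\item If $n>g$, it is uniruled. It is unirational if $n\geq g+2$, and rational if $n=g+1$ and $d$ is odd.
\end{enumerate}
\end{maintheorem}

The bounds on $n$ exclude nothing of interest for this question: $\VSP(f,n)$ is finite or empty for $n\leq N/3$, and it is the whole Hilbert scheme of $n$ points of the plane for $n\geq N$. Part (ii) makes Mukai's K3 surface the first term of an infinite sequence of varieties with trivial canonical bundle, of dimension $d^2-6d+2$.

Part of the argument works in any number of variables. Recall that the generic rank is the least $n$ for which a general form is a sum of $n$ powers.

\begin{maintheorem}\label{theo:B}
Let $f$ be a general form of degree $d$ in $k+1\geq3$ variables. Let $n_0$ be the generic rank and suppose $n_0\leq n\leq\binom{d+k}{k}$.
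\begin{enumerate}[\rm(i)]
\item If $n>n_0$, then $\VSP(f,n)$ is irreducible.
\item If $n\leq\binom{d-1}{k}$, every component of $\VSP(f,n)$ has nonnegative Kodaira dimension.
\item If $n\leq\binom{d-1}{k}-k$, every component of $\VSP(f,n)$ is of general type.
\end{enumerate}
\end{maintheorem}

For fixed $k$, the ratio $\binom{d-1}{k}/\binom{d+k}{k}$ tends to $1$ with $d$. Thus in large degree, general type is the behaviour for almost all $n$ in the range, including the generic rank.

\subsection*{Determinants, matrices and the strategy of the proof}

A set $Z$ of $n$ points gives a decomposition of $f$ exactly when $f$, seen as a linear functional, vanishes on the equations of degree $d$ of $Z$. This presents an open part of $\VSP(f,n)$ as the zero locus of a section of a vector bundle. Adjunction then suggests that determinants of forms of degree $d-3$ should give canonical forms. The difficulty is that the bundle does not extend over the configurations which fail to impose independent conditions in degree $d$. We have no description of the singularities of $\VSP(f,n)$ there.

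We bound the Kodaira dimension from both sides without describing these singularities. For the lower bound, we multiply by a cubic. This shows that the determinants of degree $d-3$ lie in the ideal of the bad configurations, which is enough for them to survive on a resolution. For the upper bound, we replace $Z$ with its Hilbert--Burch matrix. When $n=g$ we allow all stable matrices, including those which define no finite scheme. This gives a smooth compactification on which the bundle extends and its determinant is easy to compute. When $n>g$, the equations become linear in one column of the matrix, and they are governed by a skew-symmetric form.

\subsection*{Future prospects}

Two questions about ternary forms are left open. When $d$ is even and $n=g+1$, we prove uniruledness but not rational connectedness (see Remark~\ref{rem:pfaffian}). When $n=g$ and $d\geq7$, we do not determine the holomorphic forms of intermediate degree, nor whether there is a smooth model with trivial canonical bundle. In four or more variables, we do not claim that the bounds of Theorem~\ref{theo:B} are sharp.

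\subsection*{Outline of the paper}

Section~\ref{sec:1} fixes the notation, states the results on general points of the plane that we need, and proves irreducibility. Section~\ref{sec:2} constructs pluricanonical forms and settles the case $n<g$. Sections~\ref{sec:3} and~\ref{sec:4} treat the cases $n=g$ and $n>g$. In Section~\ref{sec:5} we assemble the proofs and compare the statements with earlier work. The appendix contains two general lemmas.

\section{Preliminaries and irreducibility}\label{sec:1}

\subsection*{The universal family of decompositions}

Let $W$ be a vector space of dimension $k+1\geq3$, let $\PP^k$ be the space of lines in $W$, and put $V_j=H^0(\PP^k,\cO(j))$. We identify $\Sym^dW$ with $V_d^\vee$ in such a way that $\ell^d$ is the evaluation at $\ell\in W$. We set
$$N=\dim V_d,\qquad m=d-k-1,\qquad g=\dim V_m=\binom{d-1}{k},\qquad r=N-n,$$
and we always assume $n_0\leq n\leq N$. For a finite scheme $Z\subset\PP^k$, we write $I_Z(j)\subset V_j$ for the space of sections of $\cI_Z(j)$.

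\begin{definition}
The variety $\VSP(f,n)$ is the closure, in the Hilbert scheme of $\PP^k$, of the set of reduced schemes $\{[\ell_1],\dots,[\ell_n]\}$ such that $f$ lies in the span of $\ell_1^d,\dots,\ell_n^d$.
\end{definition}

Let $U$ be the variety of sets of $n$ distinct points which impose independent conditions on $V_d$, and let
$$\cT=\cT_n=\{(Z,f)\in U\times V_d^\vee \mid f(I_Z(d))=0\}.$$
This is a vector bundle of rank $n$ over $U$, whose fibre over $Z$ is the span of the $\ell_i^d$. Hence $\cT$ is smooth and irreducible of dimension $(k+1)n$.

The fibre $\cT_f\subset U$ over a form $f$ is dense in $\VSP(f,n)$. Indeed, if the $\ell_i^d$ are dependent, we can keep a subset which is a basis of their span and move the other points to general position. Since $n\geq n_0$, the map $\cT\to V_d^\vee$ is dominant.

\begin{remark}\label{rem:general}
For general $f$, the fibre $\cT_f$ is smooth of pure dimension $(k+1)n-N$, that is, of codimension $r$ in $U$. If $\cT'\subset\cT$ is a dense open subset, then $\cT'_f$ is dense in $\cT_f$ for general $f$, by a dimension count. We can therefore shrink $U$ or $\cT$ whenever it is convenient.
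\end{remark}

\subsection*{General points of the plane}

We use two classical results. The first is the plane case of the theorem of Alexander and Hirschowitz \cite{AH}.

\begin{theorem}\label{theo:AH}
The space of ternary forms of degree $j$ which are singular at $s$ general points has dimension $\max\{0,\binom{j+2}{2}-3s\}$, except for $(j,s)=(2,2)$ and $(4,5)$, where it has dimension $1$.
\end{theorem}

In particular $n_0=\lceil N/3\rceil$ for $k=2$ and $d\geq5$. The second result is due to Gaeta \cite{Gae}; see also \cite[Chapter 3]{Eis} and \cite{ABCH}.

\begin{theorem}\label{theo:gaeta}
Let $Z\subset\PP^2$ be a general set of $\binom{a+1}{2}+j$ points, with $0\leq 2j\leq a$. The minimal resolution of its ideal has the form
$$0\longrightarrow\cO(-a-1)^{a-2j}\oplus\cO(-a-2)^{j}\longrightarrow\cO(-a)^{a-j+1}\longrightarrow\cI_Z\longrightarrow0.$$
\end{theorem}

Conversely, suppose that the maximal minors of a matrix of this shape define a finite scheme. By the Hilbert--Burch theorem, the matrix and its minors form the minimal resolution of that scheme, which has the same length. We apply these facts with $a=d-2$, so that $\binom{a+1}{2}=g$. Note also that $N-g=3d$ when $k=2$.

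\subsection*{Irreducibility}

\begin{proposition}\label{prop:irreducible}
Let $f$ be general. Then $\VSP(f,n)$ is irreducible in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $n>n_0$;
\item $k=2$, $d\geq5$ and $3n>N$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $(k,d,n)=(2,6,10)$ the variety is a K3 surface by \cite{Muk2} (see also \cite{RS}), so we exclude this case. Consider the dominant map
$$\sigma:W^n\longrightarrow V_d^\vee,\qquad(\ell_1,\dots,\ell_n)\longmapsto\sum\ell_i^d.$$
For general $f$, the fibre $\sigma^{-1}(f)$ dominates $\VSP(f,n)$ by Remark~\ref{rem:general}. By Lemma~\ref{lem:fibres}, it is enough to prove that the critical locus of $\sigma$ has codimension at least $2$.

A point is critical if and only if some nonzero $P\in V_d$ has vanishing differential at all the $\ell_i$. Suppose that the critical locus contains an irreducible hypersurface. After renumbering, its equation involves $\ell_n$. Then, for general $x_1,\dots,x_{n-1}\in\PP^k$, there are infinitely many points $x_n$ such that some hypersurface of degree $d$ is singular at $x_1,\dots,x_n$.

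In case (a) this is impossible. The sum map for $n-1$ summands is already dominant, so no hypersurface of degree $d$ is singular at $n-1$ general points.

In case (b), Theorem~\ref{theo:AH} gives $3(n-1)<N<3n$. The number $N$ is congruent to $1$ modulo $3$ if $3$ divides $d$, and to $0$ otherwise. Hence $3$ divides $d$ and $N=3(n-1)+1$. As we excluded $(d,n)=(6,10)$, we have $d\geq9$. The curve singular at $x_1,\dots,x_{n-1}$ is unique, so it has infinitely many singular points. Write its equation as $G^2H$, with $\deg G=e$ and $1\leq e\leq d/2$.

At most $e(e+3)/2$ of the general points $x_1,\dots,x_{n-1}$ lie on $G$. The others are singular points of $H$, so by Theorem~\ref{theo:AH} their number is at most $\frac13\binom{d-2e+2}{2}$. Therefore
$$N-1\leq\frac{3e(e+3)}{2}+\binom{d-2e+2}{2},$$
which is equivalent to $e(4d-7e-3)\leq2$. The left-hand side is concave in $e$. Its values at $e=1$ and $e=d/2$ are $4d-10$ and $d(d-6)/4$, and both exceed $2$. This is a contradiction.
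\end{proof}

\section{The pluricanonical forms from determinants}\label{sec:2}

In this section we assume $n\leq g$. A general $Z\in U$ then imposes independent conditions on $V_m$, and we have a rational map
$$h:U\dashrightarrow\Gr(g-n,V_m),\qquad Z\longmapsto I_Z(m).$$

\begin{proposition}\label{prop:forms}
Let $f$ be general and let $X$ be a smooth projective model of a component of $\VSP(f,n)$. Then $|2K_X|$ contains a nonempty linear system whose rational map is $h|_X$, followed by the second Veronese embedding of the Pl\"ucker embedding. In particular $\kappa(X)\geq0$, and $X$ is not uniruled.
\end{proposition}

\begin{proof}
Let $\Sigma=(\PP^k)^n/S_n$. The bundle $\cO(j)^{\boxtimes n}$, with the action that permutes the factors, descends to a line bundle $L_j$ on $\Sigma$. Its sections are the symmetric polynomials of multidegree $(j,\dots,j)$.

Since $k\geq2$, the quotient map is \'etale in codimension one, and $\cO(2K_\Sigma)\simeq L_{-2k-2}$. At any of its fixed points, a nontrivial permutation with cycles of lengths $c_i$ has age $\frac k2\sum(c_i-1)\geq1$. Thus $\Sigma$ has canonical singularities, by the Reid--Tai criterion \cite{Rei}.

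Choose a projective resolution $\mu:H\to\Sigma$ which is an isomorphism over $U$ and on which $Z\mapsto I_Z(d)$ extends to a morphism to $\Gr(r,V_d)$. We obtain an exact sequence of vector bundles
$$0\longrightarrow\cK\longrightarrow V_d\otimes\cO_H\longrightarrow\cQ\longrightarrow0.$$
Because the singularities of $\Sigma$ are canonical, we also have an inclusion
\begin{equation}\label{eq:canonical}
\mu^*L_{-2k-2}\subset\cO(2K_H).
\end{equation}

For an $n$-tuple $p=(p_1,\dots,p_n)$ of forms of the same degree, put
$$\delta_p(x_1,\dots,x_n)=\det\big(p_i(x_j)\big).$$
A product of two such determinants is symmetric. The products $\delta_p\delta_q$ with $p,q\in V_d^n$ generate a subsheaf $\mathfrak b\otimes L_{2d}$ of $L_{2d}$, where $\mathfrak b$ is an ideal sheaf on $\Sigma$. Over $U$, the $\delta_p$ are the Pl\"ucker coordinates of the quotient $V_d\to V_d/I_Z(d)$. Hence the sections $\delta_p\delta_q$ have the same ratios as a family of sections which generates $(\det\cQ)^{\otimes2}$ everywhere on $H$. It follows that $\mathfrak b\cO_H=\cO_H(-F)$ for an effective divisor $F$, and that
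\begin{equation}\label{eq:det}
(\det\cQ)^{\otimes2}\simeq\mu^*L_{2d}(-F).
\end{equation}

Now let $s,t\in V_m^n$. We claim that $\delta_s\delta_t$ is a section of $\mathfrak b\otimes L_{2m}$. For every $c\in V_{k+1}$, the tuples $cs$ and $ct$ belong to $V_d^n$, and
$$\delta_{cs}\,\delta_{ct}=\delta_s\,\delta_t\prod_{j=1}^nc(x_j)^2.$$
Given a point of $\Sigma$, choose $c$ which does not vanish on its support. The last factor is then a unit near that point, and the claim follows.

By \eqref{eq:canonical} and \eqref{eq:det}, each $\delta_s\delta_t$ defines a section of
$$\mu^*L_{2m}(-F)\subset(K_H\otimes\det\cQ)^{\otimes2}.$$
The form $f$ gives a section of $\cK^\vee$; let $H_f$ be its zero scheme. The schemes $H_f$ are the fibres of the map from the total space of $\cQ^\vee$ to $V_d^\vee$. This total space is smooth and contains $\cT$ as a dense open subset. So for general $f$, the scheme $H_f$ is smooth and projective of codimension $r$, and $\cT_f$ is dense in it. By adjunction,
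$$K_{H_f}\simeq(K_H\otimes\det\cK^\vee)|_{H_f}\simeq(K_H\otimes\det\cQ)|_{H_f}.$$
Thus the products $\delta_s\delta_t$ restrict to bicanonical forms on $H_f$. By Remark~\ref{rem:general}, they do not all vanish on any component. Finally, the $\delta_s$ are the Pl\"ucker coordinates of $h$.
\end{proof}

\begin{corollary}\label{cor:general-type}
If $n\leq g-k$ and $f$ is general, every component of $\VSP(f,n)$ is of general type.
\end{corollary}

\begin{proof}
Here $m\geq1$, so one double point imposes $k+1$ independent conditions on $V_m$. Adding $n-1$ general points, we obtain $n+k\leq g$ independent conditions. Hence, for $Z$ in a dense open subset of $U$, the differentials of the forms in $I_Z(m)$ span the cotangent space at each point of $Z$. The points of such a $Z$ are isolated in the base locus of $I_Z(m)$, so $h$ has finite fibres on this open subset. We conclude by Proposition~\ref{prop:forms} and Remark~\ref{rem:general}.
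\end{proof}

\subsection*{The case $n=g-1$}

For ternary forms, one value of $n$ below $g$ is still missing. There the map $h$ has fibres of positive dimension, and we study them inside Jacobians.

We need three standard facts. The $n$-th secant variety of an irreducible nondegenerate curve in $\PP^q$ has dimension $\min\{2n-1,q\}$ \cite{Adl}. The Jacobian of a very general plane curve of degree at least $3$ is simple \cite{CvdG}. A proper subvariety of a simple abelian variety is of general type \cite[\S10]{Uen}.

\begin{proposition}\label{prop:g-1}
Let $k=2$, $n=g-1$ and $3n>N$. For general $f$, the variety $\VSP(f,n)$ is of general type.
\end{proposition}

\begin{proof}
The varieties $H_f$ of the previous proof form a smooth projective family over an open subset of $V_d^\vee$. Bigness of the canonical bundle spreads out from the generic fibre, so we may take $f$ very general.

We have $3n-N=m^2-10$, hence $m\geq4$. Let $\gamma=\binom{m-1}{2}$ be the genus of a smooth plane curve of degree $m$. The map $h$ sends a general $Z$ to the unique curve $C$ of degree $m$ which contains it. It is dominant, because $n=h^0(\cO_C(m))$ general points of a smooth curve $C$ of degree $m$ lie on no other curve of that degree. Shrink $\cT$ so that $C$ is unique and smooth.

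Fix a general $C$. The forms $f$ which occur in pairs $(Z,f)\in\cT$ with $Z\subset C$ are dense in the cone over the $n$-th secant variety of $C$, embedded by $\cO_C(d)$. This cone lies in $H^0(\cO_C(d))^\vee$, which has dimension $N-10$. Since
$$2n-(N-10)=\gamma-1>0,$$
the cone fills that space. The pairs $(Z,f)$ with $Z\subset C$ depend on $2n$ parameters. So, after shrinking $\cT$ again, all the fibres of $(Z,f)\mapsto(C,f)$ have pure dimension $\gamma-1$.

Next, let $(Z,f)\in\cT$ and $A=\cO_C(Z)$. The restriction $V_d\to H^0(\cO_C(d))$ is surjective. Therefore the divisor $Z'$ of a section $s\in H^0(A)$ satisfies $f(I_{Z'}(d))=0$ if and only if
$$f\big(s\cdot H^0(\cO_C(d)\otimes A^{-1})\big)=0.$$
This condition defines a linear subspace of $|A|$ through $Z$. If that subspace had positive dimension for general $(Z,f)$, then $\VSP(f,n)$ would be uniruled, against Proposition~\ref{prop:forms}. We can thus assume that it is always a point.

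It follows that each fibre of $h:\cT_f\to|\cO(m)|$ maps injectively to $\Pic^n(C)$, with image of dimension $\gamma-1$. For very general $f$ and a very general fibre, the Jacobian of $C$ is simple. The components of such a fibre are therefore of general type.

Let $X$ be a smooth projective model of $\VSP(f,n)$, and consider its Iitaka fibration \cite[\S2.1.C]{Laz}. Its very general fibre has Kodaira dimension $0$. It is contracted by $h$, because $h$ is defined by pluricanonical forms. These fibres therefore cover the components of a very general fibre of $h$. A subvariety through a very general point of a variety of general type is itself of general type. So the very general fibre of the Iitaka fibration is a point, and $X$ is of general type.
\end{proof}

\section{The model with trivial canonical bundle}\label{sec:3}

In this section $k=2$, $d\geq6$ and $n=g$, so that $r=3d$. We use the birational model of the Hilbert scheme given by matrices of linear forms; see \cite{ABCH} for its place among the other models.

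Let $A$ and $B$ be vector spaces of dimensions $a=d-2$ and $a+1$. The group $G=(\GL(A)\times\GL(B))/\CC^*$ acts on
$$R=\Hom(A,B\otimes V_1).$$
We call $\varphi\in R$ \emph{stable} if $\varphi(A')\subset B'\otimes V_1$ implies $\dim B'>\dim A'$, for all subspaces $0\neq A'\subset A$ and $B'\subset B$. This is stability for representations of the Kronecker quiver with three arrows and dimension vector $(a,a+1)$. The two dimensions are coprime, so by \cite{Kin} the stable locus is a principal $G$-bundle over a smooth projective variety $M$.

Suppose that the maximal minors of $\varphi$ define a finite scheme $Z$. Then $\varphi$ is stable, since otherwise the minors would all vanish or share a factor. We have an exact sequence
\begin{equation}\label{eq:HB}
0\longrightarrow A\otimes\cO(1)\stackrel{\varphi}{\longrightarrow}B\otimes\cO(2)\longrightarrow\cI_Z(d)\longrightarrow0.
\end{equation}
By Theorem~\ref{theo:gaeta} and the uniqueness of minimal resolutions, $\varphi\mapsto Z$ is a birational map from $M$ to $U$. The next lemma allows us to extend the bundle with fibres $I_Z(d)$ to the whole of $M$.

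\begin{lemma}\label{lem:injective}
If $\varphi$ is stable, the induced map $A\otimes V_1\to B\otimes V_2$ is injective.
\end{lemma}

\begin{proof}
Write a nonzero element of the kernel as $\sum_{i=1}^te_i\otimes z_i$, where $1\leq t\leq3$, the $e_i\in A$ are independent, and the $z_i\in V_1$ are independent. For each $\lambda\in B^\vee$, the linear forms $\lambda(\varphi(e_i))$ give a syzygy among $z_1,\dots,z_t$. The linear syzygies are spanned by the Koszul ones, so they form a space of dimension $\binom t2$. Hence the $\lambda$ which kill every $\varphi(e_i)$ form a subspace of codimension at most $\binom t2\leq t$. Its annihilator $B'$ and the span $A'$ of the $e_i$ contradict stability.
\end{proof}

On the stable locus we thus have an equivariant vector bundle
$$\coker(A\otimes V_1\to B\otimes V_2)\otimes\det A\otimes(\det B)^{-1}$$
of rank $6(a+1)-3a=3d$. The scalars act trivially on it, so it descends to a vector bundle $\cK_M$ on $M$. The rule $b\otimes q\mapsto q\det[\varphi\,|\,b]$ defines a map
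$$\cK_M\longrightarrow V_d\otimes\cO_M.$$
By \eqref{eq:HB}, it identifies the general fibre of $\cK_M$ with $I_Z(d)$.

\begin{lemma}\label{lem:character}
We have $\det\cK_M\simeq K_M$.
\end{lemma}

\begin{proof}
Both line bundles come from characters of $G$. For $\det\cK_M$ the character is
$$(\det B)^6(\det A)^{-3}(\det A)^{3d}(\det B)^{-3d}=(\det A)^{3(a+1)}(\det B)^{-3a}.$$
The adjoint representation of $G$ has trivial determinant, so for $K_M$ the character is $\det R^\vee$. The two agree.
\end{proof}

\begin{proposition}\label{prop:CY}
Let $f$ be general, and let $Y$ be the normalization of the birational transform of $\VSP(f,g)$ in $M$. Then $K_Y\sim0$ and $Y$ has canonical singularities.
\end{proposition}

\begin{proof}
The form $f$ defines a section of $\cK_M^\vee$. On a dense open subset of $M$, its zero scheme agrees with $\cT_f$, which is smooth of codimension $3d$. The zero scheme may have further components, but Lemma~\ref{lem:subadjunction} allows this. Together with Lemma~\ref{lem:character}, it gives an effective Weil divisor $D$ on $Y$ with
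$$K_Y+D\sim0.$$

Let $X\to Y$ be a resolution. By Proposition~\ref{prop:forms}, there is a nonzero bicanonical form $\eta$ on $X$. Its divisor $D'$ on $Y$ is effective, and $D'+2D\sim0$. Since $Y$ is normal and projective, $D=D'=0$.

Hence the canonical sheaf of $Y$ is generated by a form $\omega$, and $\eta$ is a constant multiple of $\omega^{\otimes2}$. As $\eta$ is regular on $X$, so is $\omega$. This means that $Y$ has canonical singularities.
\end{proof}

\section{Explicit parametrizations of the decompositions}\label{sec:4}

In this section $k=2$ and $d\geq5$. We first take $n=g+j$, where either $j=1$, or $j=2$ and $d$ is even. In both cases $2j\leq a=d-2$ and $3n\geq N$, and we have $r=3d-j$.

\subsection*{The skew-symmetric form}

Theorem~\ref{theo:gaeta}, twisted by $\cO(d)$, gives for general $Z$ a resolution
$$0\longrightarrow\big(\cO(1)^{a-2j}\oplus\cO^{j-1}\big)\oplus\cO\xrightarrow{\ [\varphi\,|\,\psi]\ }\cO(2)^{a-j+1}\longrightarrow\cI_Z(d)\longrightarrow0,$$
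in which we have singled out one column $\psi$ of quadrics. Let $\Phi$ be the vector space of matrices of the shape of $\varphi$. Let $\Phi^\circ\subset\Phi$ be the open set of those which have maximal rank at every point of $\PP^2$. It is nonempty, because such matrices have two more rows than columns, so a general one drops rank in codimension $3$.

For $\varphi\in\Phi^\circ$, the cokernel $E_\varphi$ is a vector bundle of rank $2$, with
$$\det E_\varphi\simeq\cO(d),\qquad h^0(E_\varphi)=6(a-j+1)-3(a-2j)-(j-1)=r+1.$$
The spaces $H^0(E_\varphi)$ form a vector bundle over $\Phi^\circ$. Let $O$ be the open subset of its total space which consists of the pairs $(\varphi,\psi)$ whose zero scheme $Z(\psi)$ belongs to $U$. It is irreducible, and it dominates $U$ by Theorem~\ref{theo:gaeta}. For $(\varphi,\psi)\in O$ and $Z=Z(\psi)$, the Koszul complex
\begin{equation}\label{eq:koszul}
0\longrightarrow\cO\stackrel{\psi}{\longrightarrow}E_\varphi\xrightarrow{\ \psi\wedge\ }\cI_Z(d)\longrightarrow0
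\end{equation}
identifies $H^0(E_\varphi)/\CC\psi$ with $I_Z(d)$.

A form $f\in V_d^\vee$ defines a skew-symmetric form on $H^0(E_\varphi)$ by
$$\beta_{\varphi,f}(\psi,\psi')=f(\psi\wedge\psi').$$
Pairings of this kind, attached to a fixed vector bundle, were used in \cite{LO} and \cite{OO} to find equations of secant varieties and to decompose tensors. Here we let the bundle vary. From \eqref{eq:koszul} we get, for $(\varphi,\psi)\in O$,
\begin{equation}\label{eq:kernel}
(Z(\psi),f)\in\cT\quad\Longleftrightarrow\quad\psi\in\ker\beta_{\varphi,f}.
\end{equation}

\begin{lemma}\label{lem:corank}
Suppose that $r$ is even. For general $(\varphi,\psi)\in O$ there is a form $f$ such that $\ker\beta_{\varphi,f}=\CC\psi$.
\end{lemma}

\begin{proof}
Write $r=2s$ and $Z(\psi)=\{x_1,\dots,x_n\}$, with $x_i=[\ell_i]$. Since $3n\geq N$, we have $s\leq n$ and $3s\leq N$. Take $f=\ell_1^d+\dots+\ell_s^d$. Then $\beta_{\varphi,f}$ is the pullback of a nondegenerate form under the evaluation map
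$$H^0(E_\varphi)/\CC\psi\longrightarrow\bigoplus_{i=1}^sE_\varphi|_{x_i}.$$
Both spaces have dimension $2s$, so it suffices to prove that this map is injective.

By \eqref{eq:koszul}, the fibre $E_\varphi|_{x_i}$ is isomorphic to the fibre of $\cI_Z(d)$ at $x_i$. Hence the kernel is the space of forms of degree $d$ which are singular at $x_1,\dots,x_s$ and vanish at $x_{s+1},\dots,x_n$. The points are general. By Theorem~\ref{theo:AH}, this space has dimension $N-3s-(n-s)=0$.
\end{proof}

\subsection*{The case where $r$ is even}

\begin{proposition}\label{prop:unirational}
Let $f$ be general. Then $\VSP(f,n)$ is unirational for $n\geq g+1$ if $d$ is odd, and for $n\geq g+2$ if $d$ is even. If $d\geq7$ is odd, $\VSP(f,g+1)$ is rational.
\end{proposition}

\begin{proof}
Start with $n=g+j$, where $j=1$ for odd $d$ and $j=2$ for even $d$. Then $r$ is even. The space $H^0(E_\varphi)$ has odd dimension, so $\beta_{\varphi,f}$ always has a nonzero kernel.

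Let $\Omega\subset\Phi^\circ\times V_d^\vee$ be the set of pairs for which this kernel is a line $\CC\psi$ with $(\varphi,\psi)\in O$. It is open, and it is nonempty by Lemma~\ref{lem:corank}. By \eqref{eq:kernel} we have a morphism over $V_d^\vee$,
$$\rho:\Omega\longrightarrow\cT,\qquad(\varphi,f)\longmapsto(Z(\psi),f).$$
The variety $O\times_U\cT$ is irreducible and dominates $\cT$. The condition $\ker\beta_{\varphi,f}=\CC\psi$ defines a nonempty open subset of it, whose image is contained in the image of $\rho$. Thus $\rho$ is dominant. For general $f$, it restricts to a dominant rational map $\Phi\dashrightarrow\VSP(f,n)$.

To increase $n$, we add one summand at a time, as in \cite{MM}. Suppose that $(u,f)\mapsto(Z(u,f),f)$ is a dominant rational map $\CC^q\times V_d^\vee\dashrightarrow\cT_n$, with $n<N$. Then
$$(u,\ell,f)\longmapsto\big(Z(u,f-\ell^d)\cup\{[\ell]\},\,f\big)$$
is a dominant rational map $\CC^q\times W\times V_d^\vee\dashrightarrow\cT_{n+1}$. This proves unirationality in the stated range.

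Finally, let $d\geq7$ be odd and $n=g+1$. Then $\Phi$ is the space of $a\times(a-2)$ matrices of linear forms, and $\varphi$ is the matrix of linear syzygies of $Z$. So $Z$ determines $\varphi$ up to the action of $\GL_{a-2}\times\GL_a$, and $\rho$ is constant on the orbits. The function field of $\VSP(f,g+1)$ is therefore
$$\CC(\Phi)^{\GL_{a-2}\times\GL_a}.$$
This is the function field of the moduli space of representations of the Kronecker quiver with three arrows and dimension vector $(a-2,a)$. That vector is a Schur root, since $(a-2)^2+a^2-3a(a-2)<0$, and its entries are coprime, since $a$ is odd. By Schofield's theorem \cite{Sch}, the moduli space attached to an indivisible Schur root is rational.
\end{proof}

\subsection*{The case where $r$ is odd}

Only one case is not covered by the previous proposition.

\begin{proposition}\label{prop:uniruled}
If $d\geq6$ is even and $f$ is general, then $\VSP(f,g+1)$ is uniruled.
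\end{proposition}

\begin{proof}
Let $(Z,f)\in\cT$ be general, and write $Z=Z(\psi)$ with $(\varphi,\psi)\in O$. The space $H^0(E_\varphi)$ has even dimension $3d$, so the kernel of $\beta_{\varphi,f}$ has even dimension. It contains $\psi$, and hence also a section $\psi'$ independent of $\psi$. By \eqref{eq:kernel}, the rule $t\mapsto Z(\psi+t\psi')$ maps an open neighbourhood of $0$ in the affine line to $\cT_f$.

If this map were constant, $\psi'$ would vanish on $Z$. The nonzero form $\psi\wedge\psi'$ would then be singular at all the points of $Z$. This contradicts Theorem~\ref{theo:AH}, because $3n>N$. So there is a rational curve in $\VSP(f,g+1)$ through $Z$.
\end{proof}

\begin{remark}\label{rem:pfaffian}
In this case, the matrices $\varphi$ which occur lie on the locus where the Pfaffian of $\beta_{\varphi,f}$ vanishes. The rational curves above keep $\varphi$ fixed. To prove rational connectedness one would need rational curves on the Pfaffian locus itself, and we have not obtained enough control of its singularities to do so.
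\end{remark}

\section{The Kodaira dimension and the comparison with earlier results}\label{sec:5}

We can now collect the results.

\begin{proof}[Proof of Theorem~\ref{theo:A}]
The dimension is given by Remark~\ref{rem:general}, and irreducibility by Proposition~\ref{prop:irreducible}(b). Part (i) is Corollary~\ref{cor:general-type} for $n\leq g-2$ and Proposition~\ref{prop:g-1} for $n=g-1$. Part (ii) is Proposition~\ref{prop:CY}, as $3g>N$ forces $d\geq6$. Part (iii) follows from Propositions~\ref{prop:unirational} and~\ref{prop:uniruled}. Note that for $d=5$ the hypothesis $3n>N$ already gives $n\geq g+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
The three parts are Proposition~\ref{prop:irreducible}(a), Proposition~\ref{prop:forms} and Corollary~\ref{cor:general-type}.
\end{proof}

\begin{remark}
The table lists the values of $n$ for ternary forms of small degree.
$$
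\begin{array}{c|c|c|c|c|c}
d&\text{finite}&\text{general type}&K\sim0&\text{uniruled}&\text{unirational}\\ \hline
5&7&-&-&\geq8&\geq8\\
6&-&-&10&\geq11&\geq12\\
7&12&13,14&15&\geq16&\geq16\\
8&15&16,\dots,20&21&\geq22&\geq23\\
9&-&19,\dots,27&28&\geq29&\geq29\\
10&22&23,\dots,35&36&\geq37&\geq38
\end{array}
$$
The last column records the range in which we prove unirationality.
\end{remark}

Two classical results appear at the edge of the table. For $d=5$ and $n=7$, the space $\Phi$ of Section~\ref{sec:4} consists of columns of three linear forms and has a dense orbit. The proof of Proposition~\ref{prop:unirational} then gives the uniqueness of the decomposition of a general quintic, in essentially the way it is obtained in \cite{OO}. For $d=6$ and $n=10$, Proposition~\ref{prop:CY} gives a surface with trivial canonical bundle, as Mukai's theorem requires.

When $3$ divides $d$, the decompositions of minimal length of a general ternary form make up a surface. Theorem~\ref{theo:A} shows that Mukai's K3 surface is the last of these which is not of general type.

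Lastly, we compare with \cite{MM}. As we understand it, the range for rational connectedness stated there begins, for ternary forms of certain degrees, at about $N/2$ summands. For large $d$ this is smaller than $g$, and Proposition~\ref{prop:forms} rules out rational connectedness in positive dimension whenever $n\leq g$. Any such statement for ternary forms must therefore be restricted to $n>g$. Our proofs do not depend on the results of \cite{MM}.

\appendix
\section{Two general lemmas}

Statements of the following two kinds are familiar. We include proofs of the versions that we use.

\begin{lemma}\label{lem:fibres}
Let $\sigma=(\sigma_1,\dots,\sigma_N):\CC^p\to\CC^N$ be given by homogeneous polynomials of the same degree $d>0$. Suppose that $\sigma$ is a submersion outside a closed subset of codimension at least $2$. Then its general fibre is irreducible.
\end{lemma}

\begin{proof}
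Let $K$ be the algebraic closure of $\CC(\sigma)=\CC(\sigma_1,\dots,\sigma_N)$ in $\CC(x)=\CC(x_1,\dots,x_p)$. In characteristic zero, it is enough to show that $K=\CC(\sigma)$.

Put $S=K\cap\CC[x]$. Every element of $K$ becomes integral over $\CC[\sigma]$ after multiplication by a nonzero element of $\CC[\sigma]$, and it then lies in $\CC[x]$. So $K$ is the fraction field of $S$. The ring $S$ is graded, because rescaling the variables preserves $K$.

The derivations $\partial_i=\partial/\partial\sigma_i$ extend uniquely to $K$, and
$$\mathrm dw=\sum_i(\partial_iw)\,\mathrm d\sigma_i$$
for every $w\in K$. Let $w\in S$ be homogeneous of degree $e>0$. The forms $\mathrm d\sigma_i$ are independent wherever $\sigma$ is a submersion, so the functions $\partial_iw$ are regular there. By the hypothesis on the codimension, they are polynomials. Hence they belong to $S$, and they are homogeneous of degree $e-d$, or zero.

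By induction on the degree, $\partial_iw\in\CC[\sigma]$. Contracting with the Euler vector field gives
$$e\,w=d\sum_i\sigma_i\,\partial_iw\in\CC[\sigma].$$
Thus $S=\CC[\sigma]$ and $K=\CC(\sigma)$.
\end{proof}

\begin{lemma}\label{lem:subadjunction}
Let $M$ be a smooth variety, let $\cE$ be a vector bundle of rank $r$ on $M$, and let $s$ be a section of $\cE$. Let $X$ be an irreducible component of the zero scheme of $s$, at whose generic point the zero scheme is smooth of codimension $r$. Let $\nu:Y\to X\subset M$ be the normalization. Then there is an effective Weil divisor $D$ on $Y$ such that
$$K_Y+D\sim\nu^*(K_M\otimes\det\cE).$$
\end{lemma}

\begin{proof}
On a dense open subset of $Y$, adjunction gives an isomorphism
$$\alpha:K_Y\longrightarrow\nu^*(K_M\otimes\det\cE).$$
In a local frame of $\cE$, it is $\eta\mapsto\mathrm ds_1\wedge\dots\wedge\mathrm ds_r\wedge\eta$. We have to show that $\alpha$ has no pole along any prime divisor $\Gamma\subset Y$.

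Let $p=\dim Y$. Near a general point of $\Gamma$, both $Y$ and $\Gamma$ are smooth and $\nu|_\Gamma$ is an immersion. Choose analytic coordinates $u_1,\dots,u_{p-1},y_0,\dots,y_r$ on $M$ in which the image of the germ of $\Gamma$ is $\{y_0=\dots=y_r=0\}$. The $u_i$, together with a local equation $t$ of $\Gamma$, are coordinates on $Y$. Let $e\geq1$ be the least order of vanishing of the $\nu^*y_i$ along $\Gamma$. We may assume that it is attained by $y_0$.

Put $\Delta=\det(\partial s_i/\partial y_j)_{1\leq i,j\leq r}$. Then $\alpha$ sends $\mathrm du_1\wedge\dots\wedge\mathrm du_{p-1}\wedge\mathrm dt$ to
$$\pm\frac{\nu^*\Delta}{\partial(\nu^*y_0)/\partial t}$$
times a local generator. The denominator has order $e-1$ along $\Gamma$, so there is nothing to prove if $e=1$.

If $e\geq2$, the differential of $\nu$ is not injective at the points of $\Gamma$. Then $\Delta$ vanishes at their images. Otherwise the zero scheme would be smooth of codimension $r$ at such an image, it would coincide with $X$ there, and $\nu$ would be a local isomorphism onto $X$. Hence $\Delta$ belongs to the ideal $(y_0,\dots,y_r)$, and $\nu^*\Delta$ has order at least $e$ along $\Gamma$. So $\alpha$ has no pole in this case either.
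\end{proof}

\begin{thebibliography}{HOOS19}

\bibitem[\AA dl87]{Adl}
B.~\AA dlandsvik, \emph{Joins and higher secant varieties}, Math. Scand. \textbf{61} (1987), 213--222.

\bibitem[AH95]{AH}
J.~Alexander and A.~Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995), 201--222.

\bibitem[ABCH13]{ABCH}
D.~Arcara, A.~Bertram, I.~Coskun and J.~Huizenga, \emph{The minimal model program for the Hilbert scheme of points on $\PP^2$ and Bridgeland stability}, Adv. Math. \textbf{235} (2013), 580--626.

\bibitem[CvdG92]{CvdG}
C.~Ciliberto and G.~van der Geer, \emph{On the Jacobian of a hyperplane section of a surface}, in: Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992, 33--40.

\bibitem[Eis05]{Eis}
D.~Eisenbud, \emph{The geometry of syzygies}, Grad. Texts in Math. 229, Springer, 2005.

\bibitem[Gae51]{Gae}
F.~Gaeta, \emph{Sur la distribution des degr\'es des formes appartenant \`a la matrice de l'id\'eal homog\`ene attach\'e \`a un groupe de $N$ points g\'en\'eriques du plan}, C. R. Acad. Sci. Paris \textbf{233} (1951), 912--913.

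\bibitem[HOOS19]{HOOS}
J.~D. Hauenstein, L.~Oeding, G.~Ottaviani and A.~J. Sommese, \emph{Homotopy techniques for tensor decomposition and perfect identifiability}, J. Reine Angew. Math. \textbf{753} (2019), 1--22.

\bibitem[IR01]{IR}
A.~Iliev and K.~Ranestad, \emph{K3 surfaces of genus $8$ and varieties of sums of powers of cubic fourfolds}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1455--1468.

\bibitem[Kin94]{Kin}
A.~D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem[LO13]{LO}
J.~M. Landsberg and G.~Ottaviani, \emph{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. \textbf{192} (2013), 569--606.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MM13]{MM}
A.~Massarenti and M.~Mella, \emph{Birational aspects of the geometry of varieties of sums of powers}, Adv. Math. \textbf{243} (2013), 187--202.

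\bibitem[Muk92a]{Muk1}
S.~Mukai, \emph{Fano $3$-folds}, in: Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, Cambridge Univ. Press, 1992, 255--263.

\bibitem[Muk92b]{Muk2}
S.~Mukai, \emph{Polarized K3 surfaces of genus $18$ and $20$}, in: Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, Cambridge Univ. Press, 1992, 264--276.

\bibitem[OO13]{OO}
L.~Oeding and G.~Ottaviani, \emph{Eigenvectors of tensors and algorithms for Waring decomposition}, J. Symbolic Comput. \textbf{54} (2013), 9--35.

\bibitem[RS00]{RS}
K.~Ranestad and F.-O. Schreyer, \emph{Varieties of sums of powers}, J. Reine Angew. Math. \textbf{525} (2000), 147--181.

\bibitem[Rei87]{Rei}
M.~Reid, \emph{Young person's guide to canonical singularities}, in: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 1, Amer. Math. Soc., 1987, 345--414.

\bibitem[Sch01]{Sch}
A.~Schofield, \emph{Birational classification of moduli spaces of representations of quivers}, Indag. Math. \textbf{12} (2001), 407--432.

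\bibitem[Uen75]{Uen}
K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\end{thebibliography}

\end{document}
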